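\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,mathtools,enumitem,geometry}
\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title[Best constants for Hardy--Littlewood and Pitt]{Best constants in the Hardy--Littlewood and Pitt inequalities on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The best constant in the Hardy--Littlewood inequality
$\||\xi|^{1-2/p}\hat f\|_p\le C\|f\|_p$ on the real line, $1<p\le2$, and in its reverse for $p\ge2$, is shown to be $2\Gamma(1-1/p)\sin(\pi/(2p))$. Like the constant $p-1$ for the dual Hardy operator minus identity, it comes from the power $|x|^{-1/p}$. Best constants are also obtained in the original 1927 inequalities for Fourier series, and in Pitt's inequality on the line with equal exponents and all admissible power weights. A limiting case gives a sharp entropy inequality that contains the logarithmic uncertainty principle on the line.
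\end{abstract}

\maketitle

\section{Introduction}
Let $H$ and $H^*$ be the Hardy averaging operator and its dual,
$$
Hf(x)=\frac1x\int_0^xf(t)\,dt,\qquad H^*f(x)=\int_x^\infty f(t)\,\frac{dt}t.
$$
Both $H-I$ and $H^*-I$ are isometries of $L^2(0,\infty)$ that commute with dilations, and neither preserves positivity. Kolyada \cite{Ko} found the best $L^p$ bounds for $H-I$ on nonnegative, nonincreasing functions. Ben Said and Sinnamon \cite{BS}, completing work begun in \cite{ABS}, did the same for $H^*-I$. In each case one constant comes from a characteristic function and the other from the power $x^{-1/p}$. Here are the bounds of the second kind.

\begin{theorem}[\cite{Ko,ABS,BS}]\label{known}
Suppose $f$ is nonnegative and nonincreasing on $(0,\infty)$. If $1<p\le2$, then
$$
\|(H-I)f\|_p\le(p-1)^{-1}\|f\|_p\quad\text{and}\quad(p-1)\|f\|_p\le\|(H^*-I)f\|_p.
$$
Both inequalities are reversed if $2\le p<\infty$, and all the constants are optimal.
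\end{theorem}

For a positive operator that commutes with dilations of the half-line, Minkowski's inequality shows that the $L^p$ norm is the eigenvalue at $x^{-1/p}$. Whether such a formula survives cancellation is a recurring question in this subject. Strzelecki \cite{St} showed that it fails for certain variants of $H-I$ for which it had been conjectured. For the Beurling--Ahlfors transform, which acts as $H-I$ on radial functions, the corresponding formula is Iwaniec's conjecture, recently confirmed in \cite{A}.

Perhaps the oldest instance of the question concerns the Fourier transform,
$$
\hat f(\xi)=\int_\R f(x)e^{-ix\xi}\,dx,
$$
which, on even functions, intertwines $H-I$ and $H^*-I$. The operator $Tf(y)=|y|^{-1}\hat f(1/y)$ commutes with dilations and is a multiple of an isometry of $L^2(\R)$. It satisfies $\|Tf\|_p=\||\xi|^{1-2/p}\hat f\|_p$, and its eigenvalue at $|x|^{-1/p}$ is
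\begin{equation}\label{const}
\gamma_p=2\,\Gamma\Big(1-\frac1p\Big)\sin\frac\pi{2p},\qquad1<p<\infty.
\end{equation}
The Hardy--Littlewood inequality says that $T$ is bounded on $L^p$ for $1<p\le2$ and bounded below for $p\ge2$. It was proved for Fourier series in 1927, in \cite{HL}; see \cite[Chapter XII]{Z} and, for integrals, \cite[Chapter IV]{T}. Pitt \cite{P} extended it to more general power weights.

Optimal constants are known for a few members of Pitt's family. They include the Hausdorff--Young inequality \cite{Ba,Be1}, the inequalities from $L^2$ to $L^2$ \cite{He,Be2,Y}, and those equivalent to the Hardy--Littlewood--Sobolev inequality \cite{L}. The general weighted theory, as in \cite{JT,BH,Si}, gives constants only up to a factor. To our knowledge the best constant in the Hardy--Littlewood inequality itself has remained open. We determine it for every $p$.

\begin{theorem}\label{main}
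Let $f\in L^1(\R)+L^2(\R)$ be complex-valued. Then
\begin{align}
\||\xi|^{1-2/p}\hat f\|_p&\le\gamma_p\|f\|_p\label{U1}\\
\intertext{if $1<p\le2$, and}
\gamma_p\|f\|_p&\le\||\xi|^{1-2/p}\hat f\|_p\label{U2}
\end{align}
if $2\le p<\infty$. The constant $\gamma_p$ is optimal in both, even among even, nonnegative functions that are nonincreasing on $(0,\infty)$. If $1<p<2$, then \eqref{U1} is strict for every nonzero $f\in L^p$.
\end{theorem}

The same constant governs the inequalities for series.

\begin{theorem}\label{series}
Let $f\in L^1(-\pi,\pi)$ and $c_n=\frac1{2\pi}\int_{-\pi}^\pi f(x)e^{-inx}\,dx$. If $1<p\le2$, then
\begin{align}
\sum_{n\in\Z}(|n|+1)^{p-2}|c_n|^p&\le\Big(\frac{\gamma_p}{2\pi}\Big)^p\int_{-\pi}^\pi|f(x)|^p\,dx,\label{S1}\\
\int_{-\pi}^\pi|x|^{p-2}|f(x)|^p\,dx&\le\gamma_p^p\sum_{n\in\Z}|c_n|^p.\label{S2}
\end{align}
Both inequalities are reversed if $2\le p<\infty$. All the constants are optimal.
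\end{theorem}

The proof of \eqref{U1} goes through an inequality between two functions $\Psi$ and $\Theta$ that are quadratic near zero, which is then integrated over all heights. This scheme goes back to Marcinkiewicz interpolation. It was used with exact constants by Baernstein and Montgomery-Smith \cite{BM} in their study of the Beurling--Ahlfors transform. We build $\Psi$ and $\Theta$ from $|x|^{-1/p}$, and we smooth $f$ by $(1-a^2\frac{d^2}{dx^2})^{-1}$, choosing $a$ so that the result just reaches a prescribed height. The remaining variational problem is solved exactly by the device that Sz.-Nagy \cite{N} and Modica and Mortola \cite{MM} used for one-dimensional energies.

Section 2 contains the proofs. It also contains Corollary \ref{pitt}, on Pitt's inequality, and Corollary \ref{hardy}, which compares the cosine transform with $H^*-I$. Section 3 examines $\gamma_p$ as a function of $p$ and derives the entropy inequality.

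\begin{remark}
The argument is one-dimensional. Applied in each variable, it shows that $\gamma_p^d$ is the best constant on $\R^d$ for the weight $|\xi_1\cdots\xi_d|^{1-2/p}$. We do not treat radial weights on $\R^d$ for $d\ge2$, or Pitt's inequality with unequal exponents.
\end{remark}

\section{Main results}
We write $p'=p/(p-1)$. The reflection and duplication formulas give $\gamma_p\gamma_{p'}=2\pi$ and
\begin{equation}\label{M}
\gamma_{1/s}=\sqrt{2\pi}\,\frac{M(1-s)}{M(s)},\quad\text{where}\quad M(s)=\int_0^\infty t^se^{-t^2/2}\,\frac{dt}t=2^{s/2-1}\Gamma(s/2).
\end{equation}
All our claims of optimality rest on one family of functions.

\begin{lemma}\label{test}
Let $0<s<1$, $1<p<\infty$ and, for $N>1$, set
$$
f_N(x)=\int_1^Nt^{s-1}e^{-t^2x^2/2}\,dt.
$$
Then $f_N$ is an even, positive Schwartz function, nonincreasing on $(0,\infty)$, and
\begin{equation}\label{test1}
\lim_{N\to\infty}\frac{\||\xi|^{1-s-1/p}\hat f_N\|_p}{\||x|^{s-1/p}f_N\|_p}=\gamma_{1/s}.
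\end{equation}
If $s=1/p$, then also $\|(H^*-I)f_N\|_{L^p(0,\infty)}/\|f_N\|_{L^p(0,\infty)}\to p-1$.
\end{lemma}

\begin{proof}
If $\phi$ is integrable on $(0,\infty)$ with respect to $dt/t$, then
\begin{equation}\label{approx}
\lim_{N\to\infty}\frac1{\ln N}\int_0^\infty\Big|\int_1^N\phi(tx)\,\frac{dt}t\Big|^p\frac{dx}x=\Big|\int_0^\infty\phi(t)\,\frac{dt}t\Big|^p.
\end{equation}
Indeed, in the variable $-\ln x/\ln N$ the inner integral is the convolution of $\chi_{(0,1)}$ with a rescaled $L^1$ kernel, so it converges in $L^p(\R)$ to $\chi_{(0,1)}\int_0^\infty\phi\,dt/t$. The same limit holds with $\phi(x/t)$ in place of $\phi(tx)$.

Put $\phi_s(t)=t^se^{-t^2/2}$. For $x,\xi>0$,
\begin{equation}\label{conv}
x^sf_N(x)=\int_1^N\phi_s(tx)\,\frac{dt}t,\qquad\xi^{1-s}\hat f_N(\xi)=\sqrt{2\pi}\int_1^N\phi_{1-s}(\xi/t)\,\frac{dt}t,
\end{equation}
so \eqref{test1} follows from \eqref{approx} and \eqref{M}. For the last claim, use \eqref{approx} with $\phi(t)=t^s(H^*-I)(e^{-t^2/2})$. By Fubini's theorem, $\int_0^\infty\phi\,dt/t=(1/s-1)M(s)$.
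\end{proof}

For the next three lemmas and Theorem \ref{level}, fix $1<p<2$ and write $s=1/p$ and $\gamma=\gamma_p$. For $a>0$ let $k_a(x)=\frac1{2a}e^{-|x|/a}$, so that $\hat k_a(\xi)=(1+a^2\xi^2)^{-1}$. If $f\in L^1+L^2$, then $v=k_a*f$ lies in the Sobolev space $W^{1,2}(\R)$, solves $v-a^2v''=f$, and satisfies
\begin{equation}\label{energy}
\int_\R f\bar v\,dx=\int_\R(|v|^2+a^2|v'|^2)\,dx=\frac1{2\pi}\int_\R\frac{|\hat f(\xi)|^2}{1+a^2\xi^2}\,d\xi.
\end{equation}
This is Plancherel's theorem when $f\in L^2$. It extends by density, because all three expressions are continuous on $L^1+L^2$.

Since $1/2<s<1$, the function $|x|^{-s}$ is in $L^1+L^2$. Its Fourier transform is $\gamma|\xi|^{s-1}$. Let
$$
w=k_1*|x|^{-s}\quad\text{and}\quad m=w(0).
$$
The function $w$ is even and positive, and $w$ and $w'=k_1'*|x|^{-s}$ are continuous and vanish at infinity. For $x>0$ we have $w''=w-x^{-s}$ and
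$$
w'(x)=-\frac12\int_0^\infty e^{-y}\big(|x-y|^{-s}-(x+y)^{-s}\big)\,dy<0.
$$
So $w$ decreases strictly from $m$ to $0$ on $[0,\infty)$. For $y\ge0$, define
$$
\Theta(y)=2\int_0^yw(u^{-p})\,du\quad\text{and}\quad\Psi(y)=\int_0^y\frac{2u\,du}{1+(u/\gamma)^{2p}}.
$$
The following number will be gained in Lemma \ref{space} and spent in Lemma \ref{freq}. Its two expressions agree by Plancherel's theorem.
\begin{equation}\label{kappa}
\kappa=2\int_\R w'(x)^2\,dx=\frac{\gamma^2}\pi\int_\R\frac{|\xi|^{2s}}{(1+\xi^2)^2}\,d\xi.
\end{equation}

\begin{lemma}\label{space}
We have $\Theta(y)\ge y^2$ for $0\le y\le m$. Moreover, let $J$ be an open interval, bounded or not, and suppose $v\in W^{1,2}(J)$ tends to zero at both ends of $J$ and has $\max_J|v|=m$. Then, for every $a>0$ and every measurable $f$ on $J$,
\begin{equation}\label{spaceineq}
2\int_J|fv|\,dx+a\kappa\le\int_J\Theta(|f|)\,dx+\int_J(|v|^2+a^2|v'|^2)\,dx.
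\end{equation}
\end{lemma}

\begin{proof}
The derivative $\Theta'(y)=2w(y^{-p})$ is increasing, so $\Theta$ is convex. Its tangent line at $x^{-s}$ gives
$$
\Theta(y)\ge2w(x)y+\big[\Theta(x^{-s})-2w(x)x^{-s}\big],\qquad y\ge0,\ x>0.
$$
The expression in brackets equals $w'(x)^2-w(x)^2$, since both have derivative $-2w'(x)x^{-s}$ and both tend to zero as $x\to\infty$.

Define the continuous function $\sigma:[0,m]\to[0,\infty)$ by $\sigma(0)=0$ and $\sigma(w(x))=-w'(x)$ for $x\ge0$. Using continuity at $u=0$ and $u=m$, we obtain
\begin{equation}\label{young}
2uy+\sigma(u)^2\le\Theta(y)+u^2,\qquad y\ge0,\ 0\le u\le m.
\end{equation}
The choice $u=y$ proves the first assertion.

Next let $\Sigma(u)=\int_0^u\sigma$. The substitution $u=w(x)$ shows that
$$
\Sigma(m)=\int_0^\infty w'(x)^2\,dx=\kappa/4.
$$
The function $\Sigma(|v|)$ is locally absolutely continuous, tends to zero at both ends of $J$, and takes the value $\kappa/4$. Its total variation is therefore at least $\kappa/2$, and
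\begin{equation}\label{MM}
\int_J\big(\sigma(|v|)^2+a^2|v'|^2\big)\,dx\ge2a\int_J\sigma(|v|)|v'|\,dx\ge2a\int_J\big|\big(\Sigma(|v|)\big)'\big|\,dx\ge a\kappa.
\end{equation}
Take $u=|v(x)|$ and $y=|f(x)|$ in \eqref{young}, add $a^2|v'(x)|^2$ to both sides, and integrate over $J$. Together with \eqref{MM}, this gives \eqref{spaceineq}.
\end{proof}

\begin{lemma}\label{freq}
If $a\ge0$ and $G$ is measurable on $\R$, then
$$
\frac1{2\pi}\int_\R\Psi(|\xi G(\xi)|)\,\frac{d\xi}{\xi^2}\le\frac1{2\pi}\int_\R\frac{|G(\xi)|^2}{1+a^2\xi^2}\,d\xi+a\kappa.
$$
When the right side is finite, equality requires $|G(\xi)|=\gamma a^s|\xi|^{s-1}$ almost everywhere.
\end{lemma}

\begin{proof}
As a function of $y^2$, $\Psi(y)$ is strictly concave, and its slope at $y=\gamma\eta^s$ is $(1+\eta^2)^{-1}$. Hence, for $y,\eta\ge0$,
\begin{equation}\label{tangent}
\Psi(y)\le\frac{y^2}{1+\eta^2}+\rho(\eta),\quad\text{where}\quad\rho(\eta)=\Psi(\gamma\eta^s)-\frac{\gamma^2\eta^{2s}}{1+\eta^2},
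\end{equation}
with equality only if $y=\gamma\eta^s$. We have $\rho(0)=0$ and $\rho'(\eta)=2\gamma^2\eta^{2s+1}(1+\eta^2)^{-2}$. By Tonelli's theorem and \eqref{kappa},
$$
\int_\R\rho(a|\xi|)\,\frac{d\xi}{\xi^2}=2a\int_0^\infty\frac{\rho'(\eta)}\eta\,d\eta=2\pi a\kappa.
$$
Now take $y=|\xi G(\xi)|$ and $\eta=a|\xi|$ in \eqref{tangent} and integrate against $d\xi/(2\pi\xi^2)$.
\end{proof}

\begin{lemma}\label{heights}
There is an $A\in(0,\infty)$ such that, for all $y\ge0$,
$$
\frac1{2\pi}\int_0^\infty\Psi(y/t)\,t^{p-1}\,dt=Ay^p\quad\text{and}\quad\int_0^\infty\Theta(y/t)\,t^{p-1}\,dt=A\gamma^py^p.
$$
\end{lemma}

\begin{proof}
If $\Phi$ is either $\Psi$ or $\Theta$, Tonelli's theorem gives
$$
\int_0^\infty\Phi(y/t)\,t^{p-1}\,dt=sy^p\int_0^\infty\Phi'(u)u^{-p}\,du.
$$
Let $B=\int_0^\infty\eta^{2s-2}(1+\eta^2)^{-1}\,d\eta$, which is finite because $1/2<s<1$. Substituting $u=\gamma\eta^s$, we find
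$$
s\int_0^\infty\Psi'(u)u^{-p}\,du=2s^2\gamma^{2-p}B.
$$
Substituting $u=x^{-s}$, and applying \eqref{energy} to $|x|^{-s}$ with $a=1$, we find
$$
s\int_0^\infty\Theta'(u)u^{-p}\,du=s^2\int_\R w(x)|x|^{-s}\,dx=\frac{s^2\gamma^2B}\pi.
$$
So $A=s^2\gamma^{2-p}B/\pi$ has both properties.
\end{proof}

We can now prove the inequality at a single height.

\begin{theorem}\label{level}
If $f\in L^p(\R)$ is nonzero, then
\begin{equation}\label{key}
\frac1{2\pi}\int_\R\Psi(|\xi\hat f(\xi)|)\,\frac{d\xi}{\xi^2}<\int_\R\Theta(|f(x)|)\,dx.
\end{equation}
\end{theorem}

\begin{proof}
For $a\ge0$, put
$$
E(a)=\frac1{2\pi}\int_\R\frac{|\hat f(\xi)|^2}{1+a^2\xi^2}\,d\xi.
$$
We claim that there is an $a\ge0$ for which $E(a)$ is finite and
\begin{equation}\label{claim}
E(a)+a\kappa\le\int_\R\Theta(|f|)\,dx.
\end{equation}
The map $a\mapsto k_a$ is continuous from $(0,\infty)$ to $L^{p'}$, and $\|k_a\|_{p'}\to0$ as $a\to\infty$. So $\|k_a*f\|_\infty$ depends continuously on $a>0$ and tends to zero as $a\to\infty$. This leaves two possibilities.

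The first is that $\|k_a*f\|_\infty<m$ for all $a>0$. Since $k_a*f\to f$ in $L^p$ as $a\to0$, we then have $|f|\le m$ almost everywhere, and in particular $f\in L^2$. By Plancherel's theorem and the first assertion of Lemma \ref{space},
$$
E(0)=\int_\R|f|^2\,dx\le\int_\R\Theta(|f|)\,dx.
$$
Thus \eqref{claim} holds with $a=0$.

The second is that $\|k_a*f\|_\infty=m$ for some $a>0$. Then $v=k_a*f$ is in $W^{1,2}(\R)$, so it is continuous, vanishes at infinity, and has $\max|v|=m$. Lemma \ref{space} and \eqref{energy} give
$$
2E(a)+a\kappa\le2\int_\R|fv|\,dx+a\kappa\le\int_\R\Theta(|f|)\,dx+E(a).
$$
As $E(a)$ is finite, \eqref{claim} follows.

Apply Lemma \ref{freq} with $G=\hat f$ and this value of $a$. The inequality there is strict, because $\hat f$ is a nonzero element of $L^{p'}$, whereas $|\xi|^{s-1}=|\xi|^{-1/p'}$ is not in $L^{p'}$. Combining it with \eqref{claim} proves \eqref{key}.
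\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $\gamma_2=\sqrt{2\pi}$, the case $p=2$ is Plancherel's theorem. Let $1<p<2$. We may assume that $f$ is a nonzero element of $L^p$. Apply \eqref{key} to $f/t$, multiply by $t^{p-1}$, and integrate over $t>0$. By Lemma \ref{heights},
$$
A\int_\R|\xi\hat f(\xi)|^p\,\frac{d\xi}{\xi^2}<A\gamma_p^p\int_\R|f(x)|^p\,dx,
$$
where the inequality stays strict because the right side is finite. This is \eqref{U1}.

Now let $p>2$. For every Schwartz function $g$, Parseval's formula, H\"older's inequality and \eqref{U1} show that
$$
\Big|\int_\R f\bar g\,dx\Big|\le\frac1{2\pi}\||\xi|^{1-2/p}\hat f\|_p\,\||\xi|^{1-2/p'}\hat g\|_{p'}\le\frac{\gamma_{p'}}{2\pi}\||\xi|^{1-2/p}\hat f\|_p\,\|g\|_{p'}.
$$
Since $\gamma_p\gamma_{p'}=2\pi$, this gives \eqref{U2}. Optimality in both cases follows from \eqref{test1} with $s=1/p$.
\end{proof}

On the circle, a smoothed function need not come down to zero, as Lemma \ref{space} requires. We get around this by passing to real, antiperiodic functions.

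\begin{proof}[Proof of Theorem \ref{series}]
The case $p=2$ is Parseval's identity. Let $1<p<2$. We first show that every finite sum $g(x)=\sum_{\nu\in\Z+1/2}b_\nu e^{i\nu x}$ satisfies
\begin{equation}\label{half}
\sum_\nu(|\nu|+\tfrac12)^{p-2}|2\pi b_\nu|^p\le\gamma_p^p\int_{-\pi}^\pi|g|^p\,dx.
\end{equation}

Suppose that $g$ is real. For $a\ge0$ put
$$
v_a(x)=\sum_\nu\frac{b_\nu e^{i\nu x}}{1+a^2\nu^2}\quad\text{and}\quad E(a)=2\pi\sum_\nu\frac{|b_\nu|^2}{1+a^2\nu^2}.
$$
On any interval $J$ of length $2\pi$, orthogonality gives
$$
\int_Jgv_a\,dx=\int_J\big(v_a^2+a^2(v_a')^2\big)\,dx=E(a).
$$
We claim that $E(a)+a\kappa\le\int_{-\pi}^\pi\Theta(|g|)\,dx$ for some $a\ge0$. If $\max|g|\le m$, the first assertion of Lemma \ref{space} shows that $a=0$ will do. Otherwise $\max|v_a|=m$ for some $a>0$, because $v_0=g$ and $v_a\to0$ uniformly as $a\to\infty$. Since $v_a$ is real and $v_a(x+2\pi)=-v_a(x)$, it vanishes at some $x_0$ and at $x_0+2\pi$, and $|v_a|$ attains its maximum between them. Lemma \ref{space} on $J=(x_0,x_0+2\pi)$ now proves the claim, as in the proof of \eqref{claim}.

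Define $G$ to be $2\pi b_\nu$ on $(\nu,\nu+1)$ when $\nu>0$, to be $2\pi b_\nu$ on $(\nu-1,\nu)$ when $\nu<0$, and to be zero elsewhere. Then $\frac1{2\pi}\int_\R|G|^2(1+a^2\xi^2)^{-1}\,d\xi\le E(a)$, so Lemma \ref{freq} gives
$$
\frac1{2\pi}\int_\R\Psi(|\xi G(\xi)|)\,\frac{d\xi}{\xi^2}\le\int_{-\pi}^\pi\Theta(|g|)\,dx.
$$
Applying this to $g/t$ and using Lemma \ref{heights}, we get
$$
\int_\R|\xi|^{p-2}|G|^p\,d\xi\le\gamma_p^p\int_{-\pi}^\pi|g|^p\,dx.
$$
By convexity, $\int_{|\nu|}^{|\nu|+1}\xi^{p-2}\,d\xi\ge(|\nu|+\frac12)^{p-2}$. This proves \eqref{half} for real $g$.

For complex $g$ we use the averaging argument of Marcinkiewicz and Zygmund. Apply \eqref{half} to $\operatorname{Re}(e^{i\theta}g)$ and average over $\theta$. If $\mu$ is the mean value of $|\cos\theta|^p$, the right side averages to $\mu\gamma_p^p\int_{-\pi}^\pi|g|^p\,dx$. The coefficient of $e^{i\nu x}$ in $\operatorname{Re}(e^{i\theta}g)$ is $\frac12(e^{i\theta}b_\nu+e^{-i\theta}\overline{b_{-\nu}})$. After a translation in $\theta$, its squared modulus is
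$$
\tfrac14(|b_\nu|+|b_{-\nu}|)^2\cos^2\theta+\tfrac14(|b_\nu|-|b_{-\nu}|)^2\sin^2\theta.
$$
By the concavity of $r\mapsto r^{p/2}$, the mean value of the $p$th power of the modulus is at least
$$
\mu\Big(\frac{|b_\nu|^2+|b_{-\nu}|^2}2\Big)^{p/2}\ge\mu\,\frac{|b_\nu|^p+|b_{-\nu}|^p}2.
$$
The weight in \eqref{half} is even in $\nu$, so summing proves \eqref{half} in general.

If $f$ is a trigonometric polynomial, take $g(x)=e^{ix/2}f(x)$ in \eqref{half}. Since $|n+\frac12|+\frac12\le|n|+1$, we obtain \eqref{S1}. It extends to all $f\in L^p$ by density.

To prove \eqref{S2}, assume $\sum|c_n|^p<\infty$ and extend $f$ periodically. The step function $\sum c_n\chi_{(-n-1/2,-n+1/2)}$ has Fourier transform $2\xi^{-1}\sin(\xi/2)f(\xi)$. By \eqref{U1} and the identity $\sum_{j\in\Z}(\xi+2\pi j)^{-2}=(2\sin(\xi/2))^{-2}$,
$$
\gamma_p^p\sum_n|c_n|^p\ge\int_\R|2\sin(\xi/2)|^p|f(\xi)|^p\,\frac{d\xi}{\xi^2}=\int_{-\pi}^\pi|2\sin(\xi/2)|^{p-2}|f(\xi)|^p\,d\xi.
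$$
As $|2\sin(\xi/2)|\le|\xi|$, this implies \eqref{S2}.

Now let $p>2$. If $h=\sum d_ne^{inx}$ is a trigonometric polynomial, then $\int_{-\pi}^\pi f\bar h\,dx=2\pi\sum c_n\overline{d_n}$. Use H\"older's inequality on the sum, together with \eqref{S1} for $h$ and $p'$. Taking the supremum over $h$ gives the reverse of \eqref{S1}. Using H\"older's inequality on the integral instead, together with \eqref{S2} for $h$ and $p'$, gives the reverse of \eqref{S2}.

It remains to check optimality, for $1<p<\infty$. Let $g$ be a Schwartz function and set $f(x)=\sum_{j\in\Z}g(R(x+2\pi j))$. Then $2\pi c_n=R^{-1}\hat g(n/R)$, and on $(-\pi,\pi)$ the difference $f(x)-g(Rx)$ tends to zero uniformly, faster than any power of $R$, as $R\to\infty$. By dominated convergence,
\begin{align*}
R\sum_n(|n|+1)^{p-2}|2\pi c_n|^p&\to\int_\R|\xi|^{p-2}|\hat g|^p\,d\xi,&R\int_{-\pi}^\pi|f|^p\,dx&\to\|g\|_p^p,\\
R^{p-1}\int_{-\pi}^\pi|x|^{p-2}|f|^p\,dx&\to\int_\R|x|^{p-2}|g|^p\,dx,&R^{p-1}\sum_n|c_n|^p&\to\Big\|\frac{\hat g}{2\pi}\Big\|_p^p.
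\end{align*}
Note that $g(-x)$ is the Fourier transform of $\hat g/(2\pi)$. So an improvement in any of the four inequalities would improve Theorem \ref{main} for all Schwartz functions, contradicting \eqref{test1}.
\end{proof}

The conditions on $\alpha$ and $\beta$ below describe all power weights for which Pitt's inequality holds on the line with equal exponents; see \cite{BH}. The case $p=2$ is due to Herbst \cite{He}; see also \cite{Be2,Y}.

\begin{corollary}\label{pitt}
Let $1<p<\infty$, $0\le\alpha<1/p'$ and $\beta=\alpha+2/p-1\ge0$. Put $s=\alpha+1/p$. Then, for $f\in L^1(\R)$,
$$
\||\xi|^{-\beta}\hat f\|_p\le2\,\Gamma(1-s)\sin\Big(\frac{\pi s}2\Big)\,\||x|^\alpha f\|_p,
$$
and the constant is optimal.
\end{corollary}

\begin{proof}
The hypotheses say that $1-s\le1/p\le s<1$, and the constant is $\gamma_{1/s}$. For bounded $g$ with compact support in $\R\setminus\{0\}$, let
$$
T_sg(\xi)=\int_\R|x\xi|^{1-s}e^{-ix\xi}g(x)\,\frac{dx}{|x|}.
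$$
If $g=|x|^sf$, then $T_sg=|\xi|^{1-s}\hat f$. The desired inequality therefore says that $T_s$ has norm at most $\gamma_{1/s}$ on $L^p(dx/|x|)$.

For $1/p=s$ this is \eqref{U1}. The kernel of $T_s$ is symmetric, so the same bound holds for $1/p=1-s$. The Riesz--Thorin theorem gives it for all intermediate $p$. Truncation and Fatou's lemma extend the inequality to $f\in L^1$, and \eqref{test1} shows that the constant is optimal.
\end{proof}

Theorems \ref{known} and \ref{main} are extremized by the same power, so they combine without loss. Let $\mathcal Cf(\xi)=\int_0^\infty f(x)\cos(x\xi)\,dx$.

\begin{corollary}\label{hardy}
Let $f\in L^1(0,\infty)$ be nonnegative and nonincreasing. If $1<p\le2$, then, with norms taken on $(0,\infty)$,
$$
\|\xi^{1-2/p}\mathcal Cf\|_p\le\frac{\gamma_p}2\|f\|_p\le\frac{\gamma_p}{2(p-1)}\|(H^*-I)f\|_p.
$$
Both inequalities are reversed if $2\le p<\infty$. The constant relating any two of the three norms is optimal.
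\end{corollary}

\begin{proof}
The even extension of $f$ has Fourier transform $2\mathcal Cf$, so the inequalities follow from Theorems \ref{main} and \ref{known}. By Lemma \ref{test} with $s=1/p$, the ratio of any two of the three expressions tends to $1$ along the family $f_N$.
\end{proof}

\section{Behavior of the optimal constants}
Write $s=1/p$ and let $\psi=\Gamma'/\Gamma$. The following facts can be read off from \eqref{const} and \eqref{M}.

\begin{enumerate}[label=(\alph*),leftmargin=2em]
\item The normalized constant $\gamma_p/\sqrt{2\pi}$ equals $1$ at $p=2$ and is replaced by its reciprocal when $p$ is replaced by $p'$. Kolyada's constant $(p-1)^{-1}$ has the same two properties.

\item $\gamma_p$ is strictly decreasing in $p$. Indeed, $\psi<0$ on $(0,1)$, so
$$
\frac d{ds}\ln\gamma_{1/s}=\frac\pi2\cot\frac{\pi s}2-\psi(1-s)>0.
$$

\item $(p-1)\gamma_p$ increases from $2$ to $\pi$ as $p$ goes from $1$ to $\infty$. To see this, write
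$$
(p-1)\gamma_p=2^{1-s}\sqrt\pi\,\frac{\Gamma((3-s)/2)}{\Gamma(1+s/2)}.
$$
The logarithmic derivative with respect to $s$ is at most $-\ln2-\psi(1)$, which is negative.

\item The derivative in (b), evaluated at $s=1/2$, is
$$
K=\frac\pi2-\psi(1/2)=-\frac{2M'(1/2)}{M(1/2)}=3.534\dots.
$$
This number is itself a best constant.
\end{enumerate}

\begin{proposition}\label{entropy}
If $f$ is a Schwartz function and $g=\hat f/\sqrt{2\pi}$, then
\begin{equation}\label{ent}
\int_\R|f|^2\ln|f|^2\,dx\le\int_\R|g|^2\ln(\xi^2|g|^2)\,d\xi+K\|f\|_2^2.
\end{equation}
The constant $K$ is optimal.
\end{proposition}

\begin{proof}
We may assume $\|f\|_2=1$. The function
$$
D(s)=\ln\frac{\gamma_{1/s}}{\sqrt{2\pi}}+s\ln\int_\R|f|^{1/s}\,dx-s\ln\int_\R|\xi g|^{1/s}\,\frac{d\xi}{\xi^2}
$$
is differentiable near $s=1/2$ and vanishes at that point. By \eqref{U1}, it is nonnegative for $1/2<s<1$. So $D'(1/2)\ge0$, which is \eqref{ent}.

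For optimality, take $f=f_N$ from Lemma \ref{test} with $s=1/2$, and put $L=\ln N$. The substitution $t\mapsto N/t$ in \eqref{conv} shows that $g(\xi)=N^{-1/2}f(\xi/N)$. Hence
$$
\int_\R f^2\ln f^2\,dx-\int_\R g^2\ln(\xi^2g^2)\,d\xi=\int_\R g^2\,(L-2\ln|\xi|)\,d\xi.
$$
Let $\varphi(y)=\phi_{1/2}(e^y)$. By \eqref{conv}, $e^{u/2}g(e^u)=\int_\R\varphi(y)\chi_{(y,y+L)}(u)\,dy$. The intervals $(y,y+L)$ and $(z,z+L)$ meet in an interval of length $(L-|y-z|)_+$, centered at $(y+z+L)/2$. Therefore
$$
\frac{\int_\R g^2\,(L-2\ln|\xi|)\,d\xi}{\int_\R g^2\,d\xi}=-\frac{\iint(y+z)(L-|y-z|)_+\varphi(y)\varphi(z)\,dy\,dz}{\iint(L-|y-z|)_+\varphi(y)\varphi(z)\,dy\,dz}.
$$
As $N\to\infty$, the right side tends to
$$
-2\,\frac{\int_\R y\varphi(y)\,dy}{\int_\R\varphi(y)\,dy}=-\frac{2M'(1/2)}{M(1/2)}=K.\qedhere
$$
\end{proof}

Adding \eqref{ent} to the same inequality with $f$ and $g$ interchanged cancels the entropies and leaves
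$$
\int_\R|f|^2\ln|x|\,dx+\int_\R|g|^2\ln|\xi|\,d\xi\ge-K\|f\|_2^2.
$$
This is the one-dimensional case of Beckner's logarithmic uncertainty principle \cite{Be2}, with its best constant.

\end{document}
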